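\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\del}{\partial}
\newcommand{\lap}{\triangle}
\newcommand{\grad}{\nabla}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Slow convergence in the inviscid limit]{Slow convergence in the inviscid limit for flows with bounded vorticity.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the inviscid limit of the two dimensional Navier-Stokes equations with bounded initial vorticity, on the plane or on the torus. Chemin proved that on a time interval $[0,T]$ the velocity converges in $L^2$ at the rate $\nu^{\frac12\exp(-CT)}$. It has been an open question whether the exponent must deteriorate with $T$, or whether the true rate is $\sqrt\nu$.

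We prove that the exponent must tend to zero. There is a fixed bounded initial vorticity for which, for every large $T$, the rate is no better than $\nu^{C/T}$. Such data are in fact generic among vorticities that are odd in both variables. The proof writes the viscous solution as an average of conservative copies, and uses an Euler flow which forces these copies apart. We also show that the exponent in Yudovich's stability estimate must tend to zero, and that the optimal fractional Sobolev regularity of the Euler flow map at time $t$ is of order $1/t$.
\end{abstract}
\maketitle

\section{Introduction}
In two dimensions, the Navier-Stokes equations
\begin{gather}
\label{eNS} \del_t\omega^\nu+(u^\nu\cdot\grad)\omega^\nu-\nu\lap\omega^\nu=0\\
\label{eBS} u^\nu=\grad^\perp\lap^{-1}\omega^\nu
\end{gather}
govern the vorticity $\omega^\nu$ and velocity $u^\nu$ of an incompressible fluid with viscosity $\nu$. When $\nu=0$ they are the Euler equations, and we drop the superscript. For bounded, integrable initial vorticity, Yudovich \cite{Yud} showed that the Euler equations have a unique global solution. Chemin \cite{Che} showed that for such data, and small $\nu$,
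\begin{equation}\label{eChemin}
\sup_{t\leq T}\norm{u^\nu_t-u_t}_{L^2}\leq C_T\,\nu^{\frac12\exp(-CT)}.
\end{equation}

This paper addresses the question of whether the loss in the exponent is real. There is no such loss when the Euler velocity is Lipschitz, as it is for smooth vortex patches \cite{CW,AD}. For general bounded vorticity, Seis \cite{Sei} improved \eqref{eChemin} by a logarithmic factor, and recorded the expectation that the true order is $\sqrt\nu$. Strong convergence of the vorticity was proved in \cite{CDE,CCS}, where the rates again deteriorate with time. To our knowledge, no example exhibiting a deterioration in \eqref{eChemin} was known.

We show that the rate $\sqrt\nu$ is false, and so is every other algebraic rate that is independent of $T$. Namely (Theorem \ref{tInviscid}), there is an absolute constant $C_0$ and an initial vorticity with $\abs{\omega_0}\leq1$ such that
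$$
\limsup_{\nu\to0}\ \nu^{-C_0/T}\sup_{t\leq T}\norm{u^\nu_t-u_t}_{L^2}=\infty
\qquad\text{for every }T\geq C_0.
$$
The initial vorticity depends on neither $\nu$ nor $T$, and there is no force and no boundary.

Our starting point is the mechanism behind the particle system of Iyer and Mattingly \cite{IM}, which builds on the formula of Constantin and Iyer \cite{CI}. The viscous vorticity is an average of copies of the initial vorticity, each carried by its own area preserving stochastic flow. Every copy conserves enstrophy, and the average loses only what the copies fail to have in common (see also \cite{DE}). In \cite{CDE,CCS} this representation was used to prove convergence. We use it to obtain lower bounds. This spares us from having to approximate the viscous solution, and reduces the problem to finding an Euler flow that separates nearby particles very fast on a set which is not too small.

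Most of the work lies in constructing this flow. The example of Bahouri and Chemin \cite{BC} stretches strongly, but only on a thin set, as it never folds. We modify it so that the strain near the origin, which we compute as in Kiselev and \v Sver\'ak \cite{KS}, reverses periodically. Weak waves, which unwind at prescribed times as in the Orr mechanism \cite{Orr}, then supply the folding. The resulting particle motion resembles the standard map \cite{Chi} with a very large parameter.\medskip

The construction has two consequences for the Euler equations alone. First, the H\"older exponent of the solution map in the energy norm is at most $C_0/T$ on $[0,T]$ (Theorem \ref{tStability}). Thus the loss in Yudovich's stability estimate is also real. Second, the flow map at time $t$ need not belong to $W^{s,1}$ when $s\geq C/t$ (Theorem \ref{tFlow}), and this order is sharp. Bru\`e and Nguyen \cite{BN} found the order $1/t$ for general drifts with exponentially integrable gradient, but their examples do not solve the Euler equations. The Euler examples in \cite{BC,Jeo} lose regularity in $L^p$ based spaces with $p>1$.

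We do not determine how fast the best exponent in \eqref{eChemin} decays. Our result places it between $\frac12e^{-CT}$ and $C_0/T$. We also stress that our initial data are only known to be bounded.

\section{The stochastic flows}\label{sFlows}

In this section we fix notation, recall the standard facts we need, and explain the strategy. The domain is either $\R^2$ or the torus $[-1,1)^2$. The proofs cover both cases, and trajectories on the torus are always lifted to the plane. We write $\grad^\perp=(-\del_2,\del_1)$, $B_r$ for the disk of radius $r$ about the origin, and $Q$ for the quadrant $(0,\infty)^2$ or $(0,1)^2$ respectively. Constants $c,C$ are absolute, while $c_T,C_T$ may depend on $T$.

Let $\B$ be the set of all functions that are odd in $x_1$ and in $x_2$, bounded by $1$ in absolute value, and (on the plane) supported in $[-1,1]^2$. This is a complete metric space under the $L^1$ distance. We say a property holds for \emph{generic} $\omega_0\in\B$ if it holds on a dense $G_\delta$ subset.

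We use the following parts of the Yudovich theory (see \cite{Yud,Che} and \cite[Chapter 8]{MB}). A velocity field obeys
\begin{equation}\label{eLogLip}
\abs{u(x)}\leq C\norm{\omega}_{L^1\cap L^\infty},\qquad
\abs{u(x)-u(y)}\leq C\norm{\omega}_{L^1\cap L^\infty}\abs{x-y}\ln\frac1{\abs{x-y}}
\end{equation}
when $\abs{x-y}\leq\frac12$. For mean zero, compactly supported data with $\abs{\omega_0}\leq1$ and $\norm{\omega_0}_{L^1}\leq4$, and any $\nu\geq0$, the system \eqref{eNS}--\eqref{eBS} has a unique global solution obeying the same two bounds. Its velocity depends continuously, in $C([0,T];L^2)$, on the initial velocity in $L^2$. By interpolation, any two such velocity fields satisfy
\begin{equation}\label{eInterp}
\norm{u-\tilde u}_{L^\infty}\leq C\norm{u-\tilde u}_{L^2}^{1/2}.
\end{equation}
The Euler flow $X_t$ preserves area, and $\omega_t=\omega_0\circ X_t^{-1}$. By \eqref{eLogLip}, the distance $d_t$ between two trajectories satisfies
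\begin{equation}\label{eHolder}
d_t\leq d_s^{\exp(-C\abs{t-s})},
\end{equation}
provided $d_s$ is small in terms of $\abs{t-s}$. When $\omega_0\in\B$, the symmetry persists, and $X_t$ fixes the origin and preserves $Q$. Weak-$*$ convergence in $\B$ is equivalent to $L^2$ convergence of the initial velocities, and so implies uniform convergence of the flows on bounded time intervals.\medskip

For $\nu>0$, let $W$ be a planar Wiener process, and consider
\begin{equation}\label{eSDE}
dX^\nu_t=u^\nu_t(X^\nu_t)\,dt+\sqrt{2\nu}\,dW_t,\qquad X^\nu_0(x)=x.
\end{equation}
For each path of $W$ this defines a flow of area preserving homeomorphisms, and
\begin{equation}\label{eCI}
\omega^\nu_t=\E\left[\omega_0\circ(X^\nu_t)^{-1}\right].
\end{equation}
This is the formula of \cite{CI}; see \cite{CDE,CCS} for bounded data.

To see how \eqref{eCI} yields lower bounds, suppose for a moment that $\omega_0=f\circ X_T$ with $f$ smooth. Since every copy $f\circ X^\nu_T$ has the same $L^2$ norm as $f$, we find
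\begin{equation}\label{eIdea}
\int(\omega_T-\omega^\nu_T)f=\frac12\,\E\norm{f\circ X_T-f\circ X^\nu_T}_{L^2}^2.
\end{equation}
The left hand side is controlled by $\norm{u_T-u^\nu_T}_{L^2}$. On the other hand, the noise makes $\E f\circ X^\nu_T$ nearly constant on very small scales, whatever the drift $u^\nu$ may be. So if $f\circ X_T$ oscillates on these scales, the velocities cannot be close.

In Section \ref{sEuler} we construct Euler solutions to which a local version of this argument applies. Section \ref{sInviscid} treats the inviscid limit and the stability estimate, and Section \ref{sFlow} the regularity of the flow.

\section{Construction of the Euler solutions.}\label{sEuler}
In this section we fix an integer $T\geq1$, and let $L$ be a large parameter. Our aim is a flow that magnifies distances of size $e^{-cTL}$ to size $e^{-CL}$, on a set of area $e^{-CL}$. The point is that $c$ and $C$ do not depend on $T$.

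\begin{definition}
Given an Euler velocity $u$, we call a continuous path $(y_t)_{t\leq T}$ a \emph{pseudo-orbit} if
$$
\sup_{t\leq T}\Big\lvert y_t-y_0-\int_0^tu_s(y_s)\,ds\Big\rvert\leq e^{-12L}.
$$
\end{definition}

\begin{proposition}\label{pMain}
There is an absolute constant $\lambda>0$, with $1/\lambda$ an integer, such that the following holds. Let $T\geq1$ be an integer, $\bar\omega\in\B$, and $L$ be large in terms of $T$. Then there exist $\omega_0\in\B$, $\beta\in[e^{-L},1]$, a vector $h$ with $0<\abs h\leq e^{-\lambda TL}$, and a smooth function $f$ supported in $(0,1)^2$ with $\abs f\leq2$ and $\abs{\grad f}\leq e^{12L}$, with the properties below. Here $X$ is the Euler flow with initial vorticity $\omega_0$, and $F=f\circ X_T$.
\begin{enumerate}
\item\label{iClose} $\norm{\omega_0-\bar\omega}_{L^1}\leq1/L$.
\item\label{iOsc} $\abs{F(x+h)-F(x)}\geq e^{-L}$ on a set $E\subset(0,1)^2$ of area at least $e^{-23L}$.
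\item\label{iLocal} If $y$ is a pseudo-orbit and $f(y_T)\neq0$, then $\omega_0(y_0)=\beta F(y_0)$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. The vorticity $\omega_0$ has four parts. A \emph{background} produces an oscillating linear strain of size $L$ in a small disk. The other three parts lie inside this disk, and are best viewed in a frame that moves with the strain. In the first half of each unit of time, a \emph{grating} produces a rapidly oscillating vertical shear. In the second half, a \emph{vortex} produces a smooth horizontal shear. The last part is the \emph{tracer} $\beta F$, which is too weak to affect the stretching.

We first choose parameters. Fix a smooth $1$-periodic function $g$ with
$$
\abs g\leq11,\qquad g\geq8\text{ on }[0,\tfrac12],\qquad g\leq8\text{ on }[\tfrac12,1],\qquad\min g<0,\qquad\max g>10,
$$
which takes the values $0$ and $10$ only finitely often in each period. Let $\tau$ be the measure of $\{g<0\}\cap[0,1]$. Choose an integer $1/\lambda\geq1000$ so large that $m=4+\pi\lambda g'/8$ satisfies $3\leq m\leq5$ and $\abs{m'}\leq\frac14$. Set
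\begin{gather*}
\epsilon=e^{-\lambda L},\qquad\delta=\epsilon^4,\qquad\alpha=\epsilon^5,\qquad K=\epsilon^{-10},\qquad\beta=\epsilon^{50},\\
R_0=1/L,\qquad R_1(t)=e^{-Lm(t)},\qquad R_2=e^{-8L}.
\end{gather*}
Let $0\leq\phi\leq1$ be smooth, equal to $1$ on $[-1,1]$, and supported in $(-2,2)$. For $s>-4$ define
$$
U(s)=\frac1{2\pi}\int_{\R^2}\frac{\phi(y_1-6)\phi(y_2+6)}{s-y_2}\,dy,
$$
and note that $U'<0$. Put $w=\frac15\tau\delta(U(0)-U(4))$ and $c_j=-j\tau\delta U(0)$. The profiles of the vortex, the gratings and the tracer are
\begin{align*}
\zeta^{\mathrm v}(z)&=\delta\,\phi(z_1-6)\phi(z_2+6),\\
\zeta^j(z)&=\alpha\,\phi\Big(\frac{z_1-c_j}w\Big)\phi(z_2-6)\cos(Kz_1),\qquad j=0,\dots,T-1,\\
f_*(z)&=z_1\phi(z_1)\phi(z_2).
\end{align*}

We will assign vorticity to each particle according to what its trajectory does later. This leads to a fixed point problem. Given any $\omega_0\in\B$, let $\omega_t$ and $X_t$ be its Euler solution and flow. For $x\in Q$ and $i=0,1,2$ set
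$$
\chi_i(x)=\max_{t\leq T}\phi\big(\abs{X_t(x)}/R_i(t)\big).
$$
Let $\sigma(t)$ be the value at the origin of $\del_1u_1^{\mathrm{out}}$, where $u^{\mathrm{out}}$ is the velocity generated by $\omega_t\one_{\{\abs y>R_2\}}$. Let $a(t)$ be the point of $[-6\lambda L,6\lambda L]$ closest to $\frac\lambda2Lg(0)+\int_0^t\sigma$. The moving frame is defined by
$$
A_t=\begin{pmatrix}e^{a(t)}&0\\0&e^{-a(t)}\end{pmatrix},\qquad
\Gamma_t(z)=A_t\big(e^{-10L}(1,1)+e^{-11L}z\big),\qquad Z_t=\Gamma_t^{-1}\circ X_t.
$$
Both coordinates of any point of $\Gamma_t([-10,10]^2)$ lie between $\frac12\epsilon^6e^{-10L}$ and $2\epsilon^{-6}e^{-10L}$. In particular this set is contained in $Q\cap B_{R_2/2}$. Fix a continuous $0\leq\phi_*\leq1$ which equals $1$ on $[-9,9]^2$ and is supported in $[-10,10]^2$, and put $\chi_*=\min_{t\leq T}\phi_*\circ Z_t$. Now define $\Psi(\omega_0)$ on $Q$ by
\begin{equation}\label{ePsi}
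\Psi(\omega_0)=\big[(1-\chi_0)\bar\omega+\chi_0-2\chi_1+\chi_2\big]
+\chi_*\Big[\zeta^{\mathrm v}\circ Z_0+\sum_{j=0}^{T-1}\zeta^j\circ Z_j+\beta f_*\circ Z_T\Big],
\end{equation}
and extend it to be odd in both variables.

Since $\chi_i=1$ wherever $\chi_{i+1}>0$, the first bracket (the background) takes values in $[-1,1]$. It vanishes on every particle that ever enters $B_{R_2}$, and hence wherever $\chi_*>0$. The second bracket is bounded by $2\delta$. By \eqref{eHolder}, the cutoffs are supported in $B_1$ for large $L$. Thus $\Psi$ maps $\B$ into itself.

Further, $X$ and $a$ depend continuously, in the uniform norm, on $\omega_0$ in the weak-$*$ topology. So $\Psi$ is a continuous map of the compact convex set $\B\subset\dot H^{-1}$, and Schauder's theorem provides a fixed point. From now on $\omega_0$ is such a fixed point, defined pointwise by \eqref{ePsi}. No uniqueness or stability of it will be needed.\medskip

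To compute the strain we use the quantity
$$
S(r)=\frac4\pi\int_{Q\cap\{r<\abs y<1\}}\frac{y_1y_2}{\abs y^4}\,\omega(y)\,dy,
$$
which we denote by $S_t(r)$ when $\omega=\omega_t$. If $\abs\omega\leq1$, the region $r<\abs y<r'$ contributes at most $\frac2\pi\ln(r'/r)$ in absolute value. It contributes exactly this amount if $\omega=1$ on its intersection with $Q$.

\begin{lemma}\label{lKS}
Let $\omega$ be odd in both variables, with $\abs\omega\leq1$ and $\norm\omega_{L^1}\leq4$. Then
\begin{equation}\label{eKS}
\abs{u(x)-S(\abs x)(x_1,-x_2)}\leq C\abs x\qquad\text{for }0<\abs x\leq\tfrac14.
\end{equation}
Suppose further that $\omega=0$ in $B_R$ for some $R\leq\frac14$, and let $\sigma=\del_1u_1(0)$. Then $\abs{\sigma-S(R)}\leq C$, and in $B_{R/2}$ the field $\tilde u=u-\sigma(x_1,-x_2)$ satisfies $\abs{\tilde u}\leq C\abs x^2/R$ and $\abs{\grad\tilde u}\leq C\abs x/R$.
\end{lemma}

This is a simple form of the key lemma of \cite{KS} (see also \cite{Zla}), and is proved in Appendix \ref{aKS}.

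\begin{lemma}\label{lStrain}
For all $t\leq T$ we have $\abs{\sigma(t)-\frac\lambda2Lg'(t)}\leq C_T\ln L$.
\end{lemma}
\begin{proof}
By \eqref{eLogLip}, a particle in $B_R$ needs a time $c/\ln(1/R)$ to leave $B_{2R}$, forwards or backwards. As the flow preserves area, for small $R$ we get
\begin{equation}\label{eFlux}
\big\lvert\{x:\min_{t\leq T}\abs{X_t(x)}\leq R\}\big\rvert\leq C_TR^2\ln(1/R).
\end{equation}
In $Q\cap B_{R_0}$ we have $\omega_t=1$, except on particles with $\chi_1>0$. By \eqref{eFlux} these occupy an area of at most $C_TLe^{-6L}$. Hence
\begin{equation}\label{eOuter}
S_t(r)=\tfrac2\pi\ln(1/r)+O(\ln L)\qquad\text{for }Le^{-3L}\leq r\leq R_0.
\end{equation}
For smaller $r$, we bound the contribution of the remaining annulus in absolute value. This shows that for any fixed $c_T>0$ and large $L$,
\begin{equation}\label{eSLower}
S_t(e^{-\xi L})\geq\tfrac2\pi L\min\{\xi,6-\xi\}-C_T\ln L\geq\tfrac12L\min\{\xi,1\}
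\qquad\text{for }c_T\leq\xi\leq5.
\end{equation}

Let $\theta=L^{-1/2}$. We claim that $\omega_t(y)=1$ whenever $y\in Q$ satisfies
\begin{equation}\label{eSector}
\theta\leq y_1/y_2\leq1/\theta\qquad\text{and}\qquad LR_1(t)\leq\abs y\leq e^{-2L}.
\end{equation}
It suffices to show that the trajectory with $x(t)=y$ has $\abs{x(s)}>2R_1(s)$ for all $s\in[0,T]$. By \eqref{eHolder} we have $\abs{x(s)}\leq e^{-c_TL}$. So \eqref{eSLower} applies for as long as $\abs{x(s)}\geq2R_1(s)$, and we argue by continuity.

Consider $s\geq t$. On the ray $x_1=\theta x_2$, equation \eqref{eKS} gives
$$
\frac d{ds}(x_1-\theta x_2)\geq\big(2S_s(\abs x)-C/\theta\big)x_1>0.
$$
Thus the trajectory remains in the cone $x_1\geq\theta x_2$, in which $\dot x_1\geq(S_s(\abs x)-C/\theta)x_1>0$. While $x_1\leq e^{-2L}$ we have $\abs x\leq e^{-L}$, and so $\dot x_1\geq Lx_1/3$. Since $y_1\geq\theta\abs y/2\geq3R_1(t)$ and $\abs{m'}\leq\frac14$, we conclude
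$$
\abs{x(s)}\geq x_1(s)\geq\min\{3R_1(t)e^{L(s-t)/3},e^{-2L}\}\geq3R_1(s).
$$
For $s\leq t$ the same argument applies with $x_1$ and $x_2$ interchanged. This proves the claim.

The angles excluded in \eqref{eSector} contribute only $O(\theta^2L)=O(1)$ to $S_t(R_2)$. Next, in $Q\cap B_{R_1(t)}$ we have $\omega_t=-1$, except on particles with $\chi_2>0$. These occupy an area of at most $C_TLR_2^2$, so their contribution from $\abs y>LR_2$ is $O(1)$. The two annuli $R_i<\abs y<LR_i$, $i=1,2$, contribute $O(\ln L)$. Using \eqref{eOuter} with $r=e^{-2L}$ and summing,
$$
S_t(R_2)=\tfrac2\pi Lm(t)-\tfrac2\pi L(8-m(t))+O(\ln L)=\tfrac\lambda2Lg'(t)+O(\ln L).
$$
The second part of Lemma \ref{lKS}, applied to $u^{\mathrm{out}}$, finishes the proof.
\end{proof}

For the rest of this section, $A\lesssim B$ means $A\leq L^{C_T}B$. We write $o(1)$ for a quantity that tends to $0$ as $L\to\infty$ with $T$ fixed. For a function of $(t,z)$, this will mean that its supremum over the indicated range of $z$ tends to $0$ in $L^1(dt)$. We also set $I_j=[j,j+\frac12]$ and $J_j=[j+\frac12,j+1]$.

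By Lemma \ref{lStrain}, the truncation in the definition of $a$ has no effect. Thus $\dot a=\sigma$, and the aspect ratio $\mu=e^{-2a}$ satisfies
\begin{equation}\label{eMu}
\epsilon^{g(t)}\lesssim\mu(t)\lesssim\epsilon^{g(t)}.
\end{equation}
Let $v$ be the velocity in the moving frame, so that $\del_tZ_t=v_t(Z_t)$. Let $\zeta_t$ equal $\omega_t\circ\Gamma_t$ on $[-10,10]^2$ and $0$ elsewhere, so that $\abs{\zeta_t}\leq2\delta$. The only vorticity in $B_{R_2}$ is $\zeta_t\circ\Gamma_t^{-1}$ and its three reflections. Changing variables in the Biot-Savart law shows that on $[-10,10]^2$
\begin{equation}\label{eV}
v_t=\grad^\perp G*\zeta_t+r_t,\qquad G(z)=\frac1{4\pi}\ln(z_1^2+\mu^2z_2^2),\qquad\norm{r_t}_{C^1}\leq\epsilon^{100}.
\end{equation}
Here $r_t$ comes from the nonlinear part of $u^{\mathrm{out}}$, from the reflections, and (on the torus) from the smooth part of the kernel. To check the bound on $r_t$, note that the reflections have mass at most $Ce^{-22L}$, and are at distance at least $\epsilon^6e^{-10L}$. Together with Lemma \ref{lKS}, this bounds the three fields by $Ce^{-12L}\epsilon^{-12}$, and their gradients by $Ce^{-2L}\epsilon^{-12}$. Passing to the moving frame costs factors of $e^{11L}\epsilon^{-6}$ and $\epsilon^{-12}$ respectively, and $e^{-L}\leq\epsilon^{1000}$.

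With $\varrho=z_1^2+\mu^2z_2^2$, direct computation gives
\begin{gather}
\label{eG1}\int_{[-20,20]^2}\abs{\grad G}\leq C(1+\abs{\ln\mu}),\qquad\int_{[-20,20]^2}\abs{\del_2G}\leq C\mu,\\
\label{eG2}\abs{\del_1^2G}\leq\frac1\varrho,\qquad\abs{\del_1\del_2G}\leq\frac\mu\varrho,\qquad\abs{\del_2^2G}\leq\frac{\mu^2}\varrho,\qquad\int_\R\frac{dz_1}\varrho=\frac\pi{\mu\abs{z_2}}.
\end{gather}
From \eqref{eMu}--\eqref{eG1} we obtain, on $[-10,10]^2$,
\begin{equation}\label{eSlow}
\abs{v}\lesssim\delta\quad\text{for all }t\leq T,\qquad\abs{v_1}\lesssim\epsilon^{12}\quad\text{for }t\in I_j.
\end{equation}
So a trajectory that visits $[-8,8]^2$ moves a distance $\lesssim\delta$ during all of $[0,T]$. Consequently $\chi_*=1$ on the support of each term it multiplies in \eqref{ePsi}. This means that
$$
\zeta_t=\zeta^{\mathrm v}_t+\sum_j\zeta^j_t+\zeta^{\mathrm{tr}}_t,
$$
where each term is transported by $v$, and $\zeta_0^{\mathrm v}=\zeta^{\mathrm v}$, $\zeta^j_j=\zeta^j$, $\zeta^{\mathrm{tr}}_T=\beta f_*$.

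\begin{lemma}\label{lShears}
Let $0\leq i,j\leq T$ be integers. Any trajectory of $v$ with $z(i)\in[-\frac12,\frac12]\times[-\frac12,8]$ satisfies
\begin{equation}\label{eDrift}
z_1(j)-z_1(i)=-\delta\big[(j-i)\tau U(z_2(i))+o(1)\big].
\end{equation}
Further, on $[-1,1]^2$ the field $\hat v=v-\grad^\perp G*\zeta^{\mathrm{tr}}$ satisfies $\abs{\del_1\hat v_1}+\abs{\del_2\hat v_2}\leq C\delta$, and for $j<T$
\begin{align}
\label{eTwist}\delta\abs{\del_1\hat v_2}&\lesssim\epsilon,&\delta^{-1}\del_2\hat v_1&=-U'(z_2)\one_{\{g<0\}}+o(1)&&\text{on }J_j,\\
\label{eKick}\delta^{-1}\abs{\del_2\hat v_1}&\lesssim\epsilon^8,&\epsilon\delta\,\del_1\hat v_2&=k\cos(Kz_1)\one_{\{g>10\}}+o(1)&&\text{on }I_j.
\end{align}
Here $k=\frac12\int\phi$, and in the last identity we assume $\abs{z_1-c_j}\leq w/2$.
\end{lemma}
\begin{proof}
We begin with the field $v^{\mathrm v}=\grad^\perp G*\zeta^{\mathrm v}_t$ on $[-1,1]\times[-1,9]$. By \eqref{eSlow} we have $\abs{\zeta^{\mathrm v}_t-\zeta^{\mathrm v}}\lesssim\delta^2$, and $G$ is only evaluated at points with $2\leq\abs{z_1}\leq10$ and $2\leq z_2\leq18$. There $\grad G$ and $\grad^2G$ are bounded uniformly in $\mu$. The pair $(\del_2G,\del_2^2G)$ converges uniformly to $0$ as $\mu\to0$, and to $\frac1{2\pi}(z_2^{-1},-z_2^{-2})$ as $\mu\to\infty$. Thus $\abs{\grad v^{\mathrm v}}\leq C\delta$, and \eqref{eMu} and dominated convergence give
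\begin{equation}\label{eVortex}
\delta^{-1}v^{\mathrm v}_1=-U(z_2)\one_{\{g<0\}}+o(1),\qquad\delta^{-1}\del_2v^{\mathrm v}_1=-U'(z_2)\one_{\{g<0\}}+o(1).
\end{equation}
By \eqref{eG1} we have $\abs{v-v^{\mathrm v}}\lesssim\alpha=\epsilon\delta$. Integrating in time proves \eqref{eDrift}.

The vortex and the gratings stay at vertical distance at least $2$ from $[-1,1]^2$. So by \eqref{eG2} we have $\abs{\del_2v_1^{\mathrm v}}\leq C\delta\mu$ on this square. Similarly, each grating contributes at most $C\alpha$ to $\del_1\hat v_1$ and $\del_2\hat v_2$, at most $C\alpha\min\{1,\mu\}$ to $\del_2\hat v_1$, and at most $C\alpha/\mu$ to $\del_1\hat v_2$. Since $\mu\lesssim\epsilon^8$ on $I_j$ and $\epsilon^8\lesssim\mu$ on $J_j$, these bounds and \eqref{eVortex} prove everything except the last identity in \eqref{eKick}.

To prove this identity, let $t\in I_j$ and $\abs{z_1-c_j}\leq w/2$. As $\epsilon\delta=1/(\alpha K)$, we may discard any contribution to $\del_1\hat v_2$ that is small compared to $\alpha K$. This applies to the vortex and to $r_t$. Next, let $y(\cdot)$ be a trajectory in the $i^\text{th}$ grating, with $i\neq j$. Then $\abs{y_1(i)-c_i}\leq2w$ and $y_2(i)\geq4$, so \eqref{eDrift} and \eqref{eSlow} give
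$$
\abs{y_1(t)-c_j}\geq\tau\delta(U(0)-U(4))-2w-o(1)\delta\geq2w.
$$
Since $\abs{\del_1^2G}\leq z_1^{-2}$, such a grating contributes at most $C\alpha/w\leq C\epsilon^6\alpha K$.

It remains to treat $\zeta^j_t$. By \eqref{eSlow},
$$
\abs{\zeta^j_t-\zeta^j}\lesssim\alpha(K\epsilon^{12}+\delta)\lesssim\alpha\epsilon^2.
$$
So by \eqref{eG2}, replacing $\zeta^j_t$ with $\zeta^j$ causes an error $\lesssim\alpha\epsilon^2/\mu\lesssim\epsilon\alpha K$. Replacing the horizontal cutoff in $\zeta^j$ with $1$ causes an error of at most $C\alpha/w$. Finally, the Fourier transform of the conjugate Poisson kernel gives
$$
\del_1^2G*\big[\alpha\phi(z_2-6)\cos(Kz_1)\big]=\frac{\alpha K}2\cos(Kz_1)\int_\R\phi(s-6)e^{-K\mu\abs{s-z_2}}\,ds.
$$
By \eqref{eMu}, $K\mu\to0$ where $g>10$, and $K\mu\to\infty$ where $g<10$. Dominated convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pMain}]
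Let $f=f_*\circ\Gamma_T^{-1}$ and $h=e^{-11L}A_0(\epsilon^{T+11},0)$. Since $\abs{A_t^{\pm1}}\leq\epsilon^{-6}$, these obey the stated bounds, and $F=f_*\circ Z_T$ on $Q$. Property \eqref{iClose} follows from \eqref{eFlux}, because $\omega_0=\bar\omega$ wherever $\chi_0=0$.

For property \eqref{iLocal}, let $\rho_t=y_t-y_0-\int_0^tu_s(y_s)\,ds$ and $z(t)=\Gamma_t^{-1}(y_t)$. Then
$$
z(T)-z(t)=\int_t^Tv_s(z(s))\,ds+e^{11L}\int_t^TA_s^{-1}\,d\rho_s.
$$
Integrating by parts and using $\abs{\dot a}\leq CL$, the last term is $\lesssim e^{-L}\epsilon^{-6}$. As $z(T)\in[-2,2]^2$, the bound \eqref{eSlow} shows that $z$ stays in $[-3,3]^2$. On this square the only vorticity is the tracer, and so $\omega_0(y_0)=\beta F(y_0)$.

We turn to property \eqref{iOsc}. Choose $\eta=\eta(T)\in(0,\frac14]$ so that $T\tau\delta\abs{U(s)-U(0)}\leq w/8$ for $\abs s\leq\eta$. (Recall that $w/\delta$ is an absolute constant.) Let $P=\{\abs{z_1}\leq w/4,\ \abs{z_2}\leq\eta\}$. By \eqref{eDrift} and \eqref{eSlow}, any trajectory with $z(0)\in P$ satisfies
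$$
\abs{z_1(t)-c_j}\leq\tfrac25w,\qquad\abs{z_2(t)}\leq2\eta\qquad\text{for }t\in I_j.
$$
These inequalities define a rectangle of area at most $4\abs P$. Since $Kw\to\infty$, the fraction of this rectangle on which $\abs{\cos(Kz_1)}<\frac1{16T}$ is at most $\frac1{8T}$. The flow preserves area, so at least half of $P$ consists of points whose trajectories satisfy
\begin{equation}\label{eGood}
\abs{\cos(Kz_1(j))}\geq\frac1{16T}\qquad\text{for }j=0,\dots,T-1.
\end{equation}

Let $z$ be such a trajectory, and $z'$ be the trajectory starting at $z(0)+(\epsilon^{T+11},0)$. Put $p=z_1'-z_1$ and $q=\delta(z_2'-z_2)$. We show by induction that for $j=0,\dots,T$
\begin{equation}\label{eGrowth}
c_T\,\epsilon^{T+11-j}\leq\abs{p(j)}\leq C_T\,\epsilon^{T+11-j},\qquad\abs{q(j)}\leq C\abs{p(j)}.
\end{equation}
This is clear for $j=0$, so assume it holds for some $j<T$. We work under the assumption $\abs p+\abs q\leq\epsilon^{21/2}$. The estimates below improve this to $C_T\epsilon^{11}$ on $[j,j+1]$, so the assumption is justified by continuity.

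Write $\hat v(z')-\hat v(z)$ as the average of $\grad\hat v$ over the segment $[z,z']$, applied to $z'-z$. During $I_j$ this segment lies in $\{\abs{z_1-c_j}\leq w/2\}$, and by \eqref{eSlow} we have $\cos(Kz_1)=\cos(Kz_1(j))+o(1)$ on it. To handle the tracer, note that by \eqref{eHolder} the two particles stay at least $e^{-C_TL}$ apart in the original variables. So \eqref{eLogLip} shows that the tracer contributes $\lesssim\beta\epsilon^{-12}\abs{z'-z}=\epsilon^{38}\abs{z'-z}$ to $v(z')-v(z)$. Lemma \ref{lShears} now gives
\begin{align*}
\frac d{dt}\binom p{\epsilon q}&=\left[\begin{pmatrix}0&0\\k\cos(Kz_1(j))\one_{\{g>10\}}&0\end{pmatrix}+o(1)\right]\binom p{\epsilon q}&&\text{on }I_j,\\
\frac d{dt}\binom pq&=\left[\begin{pmatrix}0&-U'(z_2(0))\one_{\{g<0\}}\\0&0\end{pmatrix}+o(1)\right]\binom pq&&\text{on }J_j.
\end{align*}
Let $k'=k\abs{\{g>10\}\cap[0,1]}$ and $b=-\tau U'(z_2(0))$. Both lie between positive absolute constants. By Gronwall's lemma and \eqref{eGrowth}, the first system yields
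$$
p(j+\tfrac12)=(1+o(1))p(j),\qquad\epsilon q(j+\tfrac12)=\big(k'\cos(Kz_1(j))+o(1)\big)p(j).
$$
In view of \eqref{eGood}, $p(j+\frac12)=o(1)q(j+\frac12)$. The second system then yields
$$
p(j+1)=(b+o(1))q(j+\tfrac12),\qquad q(j+1)=(1+o(1))q(j+\tfrac12).
$$
This proves \eqref{eGrowth} for $j+1$.

At time $T$ both trajectories lie in $[-1,1]^2$, where $f_*(z)=z_1$. Thus $x=\Gamma_0(z(0))$ satisfies $\abs{F(x+h)-F(x)}=\abs{p(T)}\geq c_T\epsilon^{11}\geq e^{-L}$. The set of such $x$ has area at least $\frac12e^{-22L}\abs P\geq e^{-23L}$, which proves \eqref{iOsc}.
\end{proof}

\section{Convergence as $\nu\to0$}\label{sInviscid}
In this section we combine Proposition \ref{pMain} with a local form of \eqref{eIdea} to prove our main result. We set $C_0=1000/\lambda$.

\begin{theorem}\label{tInviscid}
On the plane and on the torus, for generic $\omega_0\in\B$ the Navier-Stokes and Euler solutions with initial vorticity $\omega_0$ satisfy
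$$
\limsup_{\nu\to0}\ \nu^{-C_0/T}\sup_{t\leq T}\norm{u^\nu_t-u_t}_{L^2}=\infty\qquad\text{for every real }T\geq C_0.
$$
\end{theorem}

Rescaling time shows that on any fixed time interval, any given algebraic rate fails for some bounded initial vorticity.

The proof rests on the next lemma. It says that if an average of copies is close to the Euler solution, then so are the individual copies.

\begin{lemma}\label{lCopies}
Let $\omega_0$, $f$ and $F$ be as in Proposition \ref{pMain}, and let $\Phi$ be a random area preserving homeomorphism. Suppose that with probability at least $1-e^{-50L}$, every $x$ is joined to $\Phi(x)$ by a pseudo-orbit. Suppose also that the velocity $\tilde u$ of $\tilde\omega=\E[\omega_0\circ\Phi^{-1}]$ satisfies $\norm{\tilde u-u_T}_{L^2}\leq e^{-50L}$. Then, for large $L$,
$$
\E\norm{F-f\circ\Phi}_{L^2}^2\leq e^{-36L}.
$$
\end{lemma}
\begin{proof}
By property \eqref{iLocal} we have $\omega_0F=\beta F^2$. For the same reason, $\omega_0\,(f\circ\Phi)=\beta F\,(f\circ\Phi)$ outside an event of probability $e^{-50L}$. On that event, the integrals of both sides are bounded by an absolute constant. Since $\norm{f\circ\Phi}_{L^2}=\norm F_{L^2}$ almost surely,
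\begin{align*}
\int(\omega_T-\tilde\omega)f&=\E\int\omega_0\,(F-f\circ\Phi)=\beta\,\E\int F\,(F-f\circ\Phi)+O(e^{-50L})\\
&=\frac\beta2\,\E\norm{F-f\circ\Phi}_{L^2}^2+O(e^{-50L}).
\end{align*}
The left hand side is at most $\norm{u_T-\tilde u}_{L^2}\norm{\grad f}_{L^2}\leq e^{-38L}$, and $\beta\geq e^{-L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tInviscid}]
Fix an integer $T\geq C_0$ and $\bar\omega\in\B$. Take $\omega_0$ from Proposition \ref{pMain}, and set $\nu=e^{-\lambda TL/3}$, so that $\abs h\leq\nu^3$ and $\nu\leq e^{-300L}$. We claim that for large $L$
\begin{equation}\label{eClaim}
\sup_{t\leq T}\norm{u^\nu_t-u_t}_{L^2}>e^{-50L}=\nu^{150/(\lambda T)}.
\end{equation}

Suppose not. Then $\abs{u^\nu-u}\leq Ce^{-25L}$ by \eqref{eInterp}. So all the trajectories of \eqref{eSDE} are pseudo-orbits on the event $\{\sup_{t\leq T}\abs{W_t}\leq e^{100L}\}$, whose complement has probability at most $C_Te^{-200L}$. By \eqref{eCI}, Lemma \ref{lCopies} applies to $\Phi=X^\nu_T$. Setting $\bar F=\E f\circ X^\nu_T$, Jensen's inequality gives
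\begin{equation}\label{eFbar}
\norm{F-\bar F}_{L^2}\leq e^{-18L}.
\end{equation}

Now let $s=\nu^3$. Since $\abs{u^\nu}\leq C$, Girsanov's theorem and Pinsker's inequality show that the laws of $X^\nu_s(x)$ and $x+\sqrt{2\nu}W_s$ are within $C\sqrt{s/\nu}=C\nu$ in total variation. The laws of $x+\sqrt{2\nu}W_s$ and $x+h+\sqrt{2\nu}W_s$ are within $C\abs h/\sqrt{\nu s}\leq C\nu$. By the Markov property,
$$
\abs{\bar F(x+h)-\bar F(x)}\leq C\nu\qquad\text{for all }x.
$$
Property \eqref{iOsc} therefore gives $\abs{F-\bar F}(x)+\abs{F-\bar F}(x+h)\geq\frac12e^{-L}$ on $E$. Hence $\norm{F-\bar F}_{L^2}\geq\frac14e^{-25L/2}$. This contradicts \eqref{eFbar}, and proves \eqref{eClaim}.

Let $\mathcal G_{T,n}$ be the set of all $\omega_0\in\B$ such that $\sup_{t\leq T}\norm{u^\nu_t-u_t}_{L^2}>\nu^{150/(\lambda T)}$ for some $\nu\in(0,\frac1n)$. This set is open, by continuous dependence on the initial data. It is dense, by \eqref{eClaim} and property \eqref{iClose}. By Baire's theorem, the intersection of these sets over all integers $T\geq C_0$ and $n\geq1$ is a dense $G_\delta$. Since $150/(\lambda\lfloor T\rfloor)<C_0/T$ for all real $T\geq C_0$, the theorem follows.
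\end{proof}

Two copies are already enough for this argument, and using them gives a statement with no viscosity in it. For $h\in\R^2$, let $u^h$ be the Euler velocity with initial vorticity $\frac12(\omega_0+\omega_0(\cdot+h))$. Note that $\norm{u^h_0-u_0}_{L^2}\leq\abs h$ when $\omega_0\in\B$.

\begin{theorem}\label{tStability}
For generic $\omega_0\in\B$,
$$
\limsup_{h\to0}\ \abs h^{-C_0/T}\sup_{t\leq T}\norm{u^h_t-u_t}_{L^2}=\infty\qquad\text{for every real }T\geq C_0.
$$
In particular the Euler solution map from $L^2$ to $C([0,T];L^2)$, restricted to velocities whose vorticity is bounded by $1$, is not H\"older continuous with exponent $C_0/T$.
\end{theorem}
\begin{proof}
Fix an integer $T\geq C_0$, and take $\omega_0$ and $h$ from Proposition \ref{pMain}. Suppose that $\sup_{t\leq T}\norm{u^h_t-u_t}_{L^2}\leq e^{-50L}$. Let $X^h$ be the flow of $u^h$, let $\xi$ equal $0$ or $h$ with equal probability, and put $\Phi(x)=X^h_T(x-\xi)$. Then the vorticity of $u^h_T$ is $\E[\omega_0\circ\Phi^{-1}]$. By \eqref{eLogLip} and \eqref{eInterp}, the path $X^h_t(x-\xi)+(1-t/T)\xi$ is a pseudo-orbit from $x$ to $\Phi(x)$. Writing $H=f\circ X^h_T$, Lemma \ref{lCopies} gives
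$$
e^{-36L}\geq\tfrac12\norm{F-H}_{L^2}^2+\tfrac12\norm{F(\cdot+h)-H}_{L^2}^2\geq\tfrac14\norm{F(\cdot+h)-F}_{L^2}^2\geq\tfrac14e^{-25L},
$$
which is false for large $L$. Hence $\sup_{t\leq T}\norm{u^h_t-u_t}_{L^2}>e^{-50L}\geq\abs h^{50/(\lambda T)}$, and we conclude by Baire's theorem as before.
\end{proof}

\section{Regularity of the flow as $t\to\infty$}\label{sFlow}
In this section we study the Euler flow itself, for which we can prove matching upper and lower bounds. We measure its regularity by
$$
D_t(h)=\int_{[-1,1]^2}\abs{X_t(x+h)-X_t(x)}\,dx.
$$

\begin{theorem}\label{tFlow}
There are absolute constants $c_1,C_1>0$ such that every $\omega_0\in\B$ satisfies
\begin{equation}\label{eFlowUpper}
D_t(h)\leq C_t\abs h^{c_1/t}\qquad\text{for all }t\geq1\text{ and }\abs h\leq1,
\end{equation}
while generic $\omega_0\in\B$ satisfies
\begin{equation}\label{eFlowLower}
\limsup_{h\to0}\ \abs h^{-C_1/t}D_t(h)=\infty\qquad\text{for all }t\geq1.
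\end{equation}
\end{theorem}

For such data and $t\geq C_1$, the map $X_t$ is not in $BV_{\mathrm{loc}}$, nor in $W^{s,1}_{\mathrm{loc}}$ for any $s\geq C_1/t$. The new part of the theorem is \eqref{eFlowLower}. The bound \eqref{eFlowUpper} is essentially contained in \cite{BN}, and we include a short proof using the method of \cite{CD}.

\begin{proof}
We have $\abs{u_s(x)-u_s(y)}\leq\abs{x-y}(M_s(x)+M_s(y))$, where $M_s$ is a constant multiple of the maximal function of $\abs{\grad u_s}$. The Calder\'on-Zygmund inequality gives $\norm{M_s}_{L^p}\leq Cp$ for $p\geq2$. So for some $c_1\in(0,1)$, the integral of $e^{2c_1M_s}$ over any set of area $4$ is at most $C$. By the inequalities of Gronwall and Jensen,
$$
\left(\frac{\abs{X_t(x+h)-X_t(x)}}{\abs h}\right)^{c_1/t}\leq\frac1t\int_0^te^{c_1M_s(X_s(x))+c_1M_s(X_s(x+h))}\,ds.
$$
As the flow preserves area, the integral of the right hand side over $[-1,1]^2$ is at most $C$. Since $\abs{X_t(x+h)-X_t(x)}\leq C_t$, this proves \eqref{eFlowUpper}.

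Now let $T\geq1$ be an integer, and take $\omega_0$ and $h$ from Proposition \ref{pMain}. By property \eqref{iOsc} and the bound on $\grad f$, we have $\abs{X_T(x+h)-X_T(x)}\geq e^{-13L}$ on $E$. By \eqref{eHolder}, this distance stays above $e^{-CL}$ throughout $[T,T+1]$. Since $\abs h\leq e^{-\lambda TL}$, there is an absolute constant $C_2$ such that
$$
\min_{t\in[T,T+1]}D_t(h)>\abs h^{C_2/T}.
$$
Thus the set of $\omega_0\in\B$ for which this inequality holds with some $0<\abs h<\frac1n$ is dense, and it is also open. Intersecting over all $T$ and $n$ proves \eqref{eFlowLower} with $C_1=3C_2$.
\end{proof}

\appendix
\section{The velocity near the origin.}\label{aKS}
This appendix contains the proof of Lemma \ref{lKS}.

\begin{proof}[Proof of Lemma \ref{lKS}]
Let $\mathcal K(x)=\frac1{2\pi}(-x_2,x_1)/\abs x^2$. By symmetry $u(0)=0$, and so for $\abs x\leq\frac14$
$$
u(x)=\int_{\abs y<1}\big[\mathcal K(x-y)-\mathcal K(-y)\big]\omega(y)\,dy+O(\abs x).
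$$
The error accounts for the region $\abs y\geq1$ and, on the torus, for the smooth part of the kernel. The region $\abs y<2\abs x$ contributes $O(\abs x)$ to the integral. In the remaining region the bracket equals $(x\cdot\grad)\mathcal K(-y)+O(\abs x^2/\abs y^3)$, and the error again integrates to $O(\abs x)$.

The off-diagonal entries of $\grad\mathcal K$ are even in each variable, so they integrate to $0$ against $\omega$. The diagonal entries are $\pm y_1y_2/(\pi\abs y^4)$. Therefore $u(x)=S(2\abs x)(x_1,-x_2)+O(\abs x)$. Since $\abs{S(2r)-S(r)}\leq C$, this proves \eqref{eKS}.

If $\omega=0$ in $B_R$, then $S(r)=S(R)$ for $r\leq R$. Thus $u-S(R)(x_1,-x_2)$ is harmonic in $B_R$, and bounded by $CR$. By interior estimates, its first and second derivatives in $B_{R/2}$ are bounded by $C$ and $C/R$ respectively. By symmetry and incompressibility, $\grad u(0)$ is the diagonal matrix with entries $\sigma$ and $-\sigma$. The remaining assertions follow from Taylor's theorem.
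\end{proof}

\end{document}
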